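\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\def\R{\mathbb R}
\def\eb{\varepsilon}
\def\m{\mathfrak m}
\def\e{\mathbf e}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}
\title[]{Non-uniqueness of energy solutions for the cubic Schr\"odinger equation in a bounded three-dimensional domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35A02, 35B27}
\keywords{non-linear Schr\"odinger equation, non-uniqueness, homogenisation, perforated domain, resolvent estimates}

\begin{abstract}
Finite-energy solutions of the Dirichlet problem for $i\partial_tu=-\Delta u+|u|^2u$ are known to be unique in every domain of dimension one or two. This is shown to be false in dimension three. A bounded domain, with boundary smooth away from one point, is constructed in which small $H^1_0$ data generate two different global solutions obeying the energy inequality. No choice of such solutions depends continuously on the data. The domain is perforated so that the resolvent of its Laplacian is close, at every scale, to that of a model operator. This resolvent estimate reduces every energy solution with suitably prepared data to a chain of unstable oscillators, which carries a sign from arbitrarily small scales to a fixed scale in finite time.
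\end{abstract}
\maketitle

\section*{Introduction}
This article concerns the defocusing cubic Schr\"odinger equation in a bounded domain $\Omega\subset\R^3$:
\begin{equation}\label{nls}
\begin{cases}
i\partial_tu=-\Delta u+|u|^2u,\quad x\in\Omega,\ t\ge0,\\
u|_{t=0}=u_0\in H^1_0(\Omega),\qquad u|_{\partial\Omega}=0.
\end{cases}
\end{equation}
It describes, for instance, a Bose--Einstein condensate held between hard walls.

The non-linearity is energy-subcritical, and a compactness argument gives a global finite-energy solution in any domain. Uniqueness is the missing hypothesis of the general theory: once it is granted, conservation of energy and continuous dependence follow (see \cite[Section 3.3]{Caz}). For arbitrary domains it is elementary in dimension one. In dimension two it was proved by Vladimirov \cite{Vl} and by Ogawa and Ozawa \cite{OO}; see \cite{BG} for more regular data.

In dimension three the known proofs rest on dispersion. They cover $\R^3$ \cite{GV,Ka}, compact manifolds without boundary \cite{BGT04} and non-trapping exterior domains \cite{An}. In smooth bounded domains the problem is globally well-posed in $H^s$ for $1<s\le3$ \cite{Pl}. On the negative side, geometry can destroy the uniform continuity of the flow \cite{BGT02}, and uniqueness fails for generalised solutions of negative regularity on the circle \cite{Ch}. Neither phenomenon gives two solutions of finite energy. As far as we know, it has remained open whether such solutions of \eqref{nls} are unique in an arbitrary three-dimensional domain.

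Our main result (Theorem \ref{th.main}) is that they are not. We find a bounded domain, with $C^\infty$ boundary away from one point, and two energy solutions for which
\begin{equation}\label{i1}
u^+(0)=u^-(0),\qquad u^+\not\equiv u^-\ \text{ on $[0,T]$, for every }T>0.
\end{equation}
Restricting the class of solutions does not restore well-posedness. There are data $u_0^{n,\pm}$, converging to the same limit in $H^1_0(\Omega)$, such that
\begin{equation}\label{i2}
\liminf_{n\to\infty}\ \sup_{0\le t\le T}\|u^{n,+}(t)-u^{n,-}(t)\|_{L^2(\Omega)}>0\qquad\text{for every }T>0,
\end{equation}
whichever energy solutions $u^{n,\pm}$ are chosen. In view of \cite{Vl,OO}, three is the lowest dimension in which this can happen.

The starting point of the proof is an idea of Cooper and Savostianov \cite[Sections 4 and 5]{CS}. They showed that, in a weak norm, a non-linear wave feels the elliptic part of its equation only through the resolvent, and that correctors and prepared initial data compensate for the roughness of that part. They used this to prove continuity of attractors. We use it to prescribe dynamics. We write down a model operator with convenient resonances, and perforate a domain until its Laplacian satisfies a corrector estimate relative to this model at every scale. Testing \eqref{nls} with the corrected modes then gives equations for their amplitudes, using no information on the solution beyond its energy. The theorems of \cite{CS} do not apply directly, since they rely on a Lipschitz estimate for the flow which \eqref{i2} excludes.

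The amplitudes form a chain of oscillators, each resting at a saddle point. The $j$th oscillator has size $r_j\to0$, energy $r_j^\beta$ and instability rate $\nu_j=r_j^{\beta-1}$, where $\beta>0$ is small. When it leaves its saddle, it pushes the next larger oscillator to the same side. Since $\sum\nu_j^{-1}<\infty$, the choice of side travels from $j=\infty$ to a fixed $j$ in finite time. The difficulty is that an oscillator cannot be followed after it has left its saddle. We take $\nu_{j+1}/\nu_j$ close to one, so that its early, linear, motion outweighs everything it does later.

Several ingredients are borrowed. Loss of predictability through instabilities at all scales goes back to Lorenz \cite{Lo}, and related mechanisms give non-uniqueness for fluids \cite{Vi,ABC,CP}. Chains of resonant modes were used for the Schr\"odinger equation in \cite{CKSTT}, and the saddle is that of the discrete self-trapping equation \cite{ELS}. The splitting of resonances in an irrational box is as in \cite{SW}. The replacement of a measure by small holes is due to \cite{CM,DM,DMM}.

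The article is arranged as follows. Section \ref{s.pre} fixes the notion of solution and collects facts on sine series. Section \ref{s.ode} treats the chain of oscillators. The domain and the corrector estimate are obtained in Section \ref{s.dom}. In Section \ref{s.red} energy solutions are compared with the chain, and \eqref{i1}, \eqref{i2} are deduced in Section \ref{s.main}. The perforation lemma is proved in Appendix \ref{s.app}.

\section*{Notations}
We write $(u,v)=\int u\bar v\,dx$, $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_p$ for the $L^p$ norm. Functions in $H^1_0$ are extended by zero, so that $\|v\|_6\le C\|\nabla v\|$ with an absolute constant. A box is an open rectangular parallelepiped with edges along the axes. Its \emph{modes} are the functions $\phi_n=\prod_{l=1}^3\sin(n_lX_l)$, $n\in\mathbb N^3$, extended by zero, where $X_l\in(0,\pi)$ are affine coordinates on the box. We put $|n|=\max_ln_l$, $\mathbf1=(1,1,1)$ and $\mathbf2=(2,1,1)$. The outer normal derivative is $\partial_{\rm n}$.

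\section{Preliminaries}\label{s.pre}
Let $E(u)=\frac12\|\nabla u\|^2+\frac14\|u\|_4^4$.

\begin{Def}
An energy solution of \eqref{nls} is a function $u\in L^\infty(\R_+;H^1_0(\Omega))$, with $\partial_tu\in L^\infty(\R_+;H^{-1}(\Omega))$, which satisfies the equation in $H^{-1}(\Omega)$, the initial condition, and $E(u(t))\le E(u_0)$ for all $t\ge0$.
\end{Def}

Such a solution is continuous in $L^2(\Omega)$ and conserves $\|u(t)\|$. The next result is classical (see \cite[Chapter 3]{Caz}). It follows from the Galerkin method, the Arzel\`a--Ascoli theorem and the compactness of $H^1_0(\Omega)\subset L^4(\Omega)$.

\begin{theorem}\label{th.ex}
Let $\Omega\subset\R^3$ be open and bounded. Every $u_0\in H^1_0(\Omega)$ generates an energy solution. If $u^n$ are energy solutions and $u^n(0)\to u_0$ in $H^1_0(\Omega)$, then a subsequence converges in $C([0,T];L^2(\Omega))$, for all $T$, to an energy solution with data $u_0$.
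\end{theorem}

\begin{lem}\label{le.pre}
{\rm(a)} Let $s=2^{1/N}$, $N\ge8$, and let $P\ne0$ be a polynomial of degree at most $7$ with integer coefficients bounded by $H$. Then $|P(s)|\ge(16H)^{1-N}$.

{\rm(b)} Let $p,q,m,n$ be positive integers with $p^2+m^2=q^2+n^2$. If $\int_0^\pi\sin pX\sin qX\sin mX\sin nX\,dX\ne0$, then $\{p,m\}=\{q,n\}$.

{\rm(c)} On a box $B$, the projections onto the modes with $n$ in a product of three intervals are uniformly bounded in $L^4(B)$ and $L^6(B)$. The projection $P_\Lambda$ onto $|n|\le\Lambda$ satisfies
\[
\|v-P_\Lambda v\|_{L^4(B)}\le C\Lambda^{-1/16}\|v\|_{H^1(B)},\qquad v\in H^1(B).
\]
\end{lem}
\begin{proof}
(a) As $s$ has degree $N$, $P(s)$ is a non-zero algebraic integer. Its $N$ conjugates are bounded by $16H$ and their product has modulus at least one.

(b) The integral vanishes unless $|p\pm m|=|q\pm n|$ for some choice of signs. Squaring gives $pm=qn$, and the claim follows.

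(c) The first statement is the theorem of M.~Riesz, applied in each variable. The odd periodic extension of $v$ lies in $H^{1/4}$, so $\|v-P_\Lambda v\|_{L^2(B)}\le C\Lambda^{-1/4}\|v\|_{H^1(B)}$. Interpolate with the bound in $L^6(B)$.
\end{proof}

\section{Transmission of a sign along a chain of oscillators}\label{s.ode}
Let $K,\varpi\in(1,2]$, $\kappa\in(0,1)$, and let $\nu_j>0$ satisfy $\nu_{j+1}=K\nu_j$. For $Y_j=(a_j,b_j,c_j)\in\mathbb C^3$, $j\ge J$, consider
\begin{equation}\label{ode}
\left\{\begin{aligned}
i\nu_j^{-1}\dot a_j&=(|a_j|^2-1)a_j-\tfrac12(a_j+b_j)+\tfrac{4K}3\kappa(|c_{j+1}|^2-1)a_j+\kappa\varpi(a_j-c_j),\\
i\nu_j^{-1}\dot b_j&=(|b_j|^2-1)b_j-\tfrac12(a_j+b_j),\\
i\nu_j^{-1}\dot c_j&=c_j-a_j+\tfrac4{3K}(|a_{j-1}|^2-1)c_j+\kappa(|c_j|^2-1)c_j.
\end{aligned}\right.
\end{equation}
For $j=J$ the term containing $a_{J-1}$ is omitted. The chain has the equilibrium $Y_j=Y_*:=(1,-1,1)$. We set $\e=(1-i,1-i,1)$.

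\begin{Def}
A $(\varrho,T_*)$-solution of \eqref{ode} is a family $Y_j\in C^1(\R_+;\mathbb C^3)$, $j\ge J$, such that for every $j$ the $j$th triple of equations holds on $[0,T_*/\nu_j]$ with an error of Euclidean norm at most $\varrho$.
\end{Def}

\begin{theorem}\label{th.ode}
There are absolute constants $\delta\in(0,1)$, $M\ge1$ and $K_0\in(1,5/4]$ with the following property. Let $1<K\le K_0$ and let $\kappa$ be sufficiently small, depending on $K$. Put
\[
T_*=\frac{K^2}{K-1}\log\frac1\kappa,\qquad \varrho=\kappa^4e^{-2T_*}.
\]
Let $n>J$, $\sigma=\pm1$, and let $(Y_j)$ be a $(\varrho,T_*)$-solution with
\begin{equation}\label{data}
Y_n(0)=Y_*+2\sigma M\kappa\,\e,\qquad Y_j(0)=Y_*\quad(j\ne n).
\end{equation}
Then for each $k$ with $J<k\le n$ there is $t_k\le T_*/\nu_k$ such that
\begin{equation}\label{sign}
\sigma(|c_k(t_k)|^2-1)\ge\frac\delta2,\qquad\text{and}\qquad
\sigma(|c_k|^2-1)\ge-\frac\delta{10},\quad|c_k|\le2\quad\text{on }[0,t_k].
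\end{equation}
\end{theorem}

\begin{proof}
In this proof $C$ is absolute, $C_K$ may depend on $K$, and $o(1)$ refers to $\kappa\to0$ with $K$ fixed. Put
\[
y_j=Y_j-Y_*,\qquad\theta=\kappa\log(1/\kappa),\qquad\mu=K^{-1/2}\in(3/4,1).
\]

\emph{Step 1: Linearisation and rough bounds.} Delete from \eqref{ode} the terms containing $\kappa$ or $a_{j-1}$, and linearise at $Y_*$. In the time $\nu_jt$ this gives $\dot y=\mathsf Ly$, which for $y=(z+z',z-z',\zeta)$ reads
\[
\dot z=-i\bar z,\qquad\dot z'=-i(z'+\bar z'),\qquad\dot\zeta=-i(\zeta-z-z').
\]
The real-linear map $\mathsf L$ has eigenvalues $\pm1$, $\pm i$, $0$, $0$, and $\mathsf L\e=\e$. The functional $\xi(y)=\frac12\Re((1+i)z)$ satisfies $\xi(\mathsf Ly)=\xi(y)$, $\xi(\e)=1$ and $|\xi(y)|\le|y|$. Hence
\begin{equation}\label{lin}
|e^{\tau\mathsf L}y-e^\tau\xi(y)\e|\le C(1+\tau)|y|,\qquad\tau\ge0.
\end{equation}
The exact system conserves $|a_j|^2+|b_j|^2+\kappa\varpi|c_j|^2$, and the errors change the square root of this quantity by at most $C\varrho T_*$. Therefore, on $[0,T_*/\nu_j]$,
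\begin{equation}\label{rough}
|a_j|\le2,\qquad\tfrac d{dt}|c_j|\le\nu_j(|a_j|+\varrho)\le3\nu_j.
\end{equation}

\emph{Step 2: The induction.} Let $(P_k)$ be the statement that, for some $0\le T\le\log(1/\kappa)\sum_{k<j\le n}\nu_j^{-1}$,
\[
|y_k(t)|\le\theta e^{-\nu_k(T-t)}\ \text{ on }[0,T],\qquad\sigma\xi(y_k(T))\ge M\kappa,\qquad|c_{k+1}(T)|\le2.
\]
By \eqref{data}, $(P_n)$ holds with $T=0$. We assume $(P_k)$, where $k>J$, and prove \eqref{sign} and $(P_{k-1})$. Define
\[
x_0=\sigma\xi(y_k(T))\in[M\kappa,\theta],\qquad\tau=\nu_k(t-T),\qquad w(t)=x_0e^\tau+\theta e^{\mu\tau}.
\]
Let $\tau'=\log(\delta/x_0)\in(0,\log(1/\kappa))$ and $T'=T+\tau'/\nu_k$. Then $T'\le T_*/\nu_{k+1}$, so the equations for all $j\le k+1$ are available on $[0,T']$. Also $\theta e^{\mu\tau'}=o(1)$. For $0\le t_1\le t\le T'$ we thus have
\begin{equation}\label{w}
\kappa^{-3}\varrho\le w(t_1)\le e^{-\mu\nu_k(t-t_1)}w(t),\qquad w(t)\le2\delta.
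\end{equation}
We claim that on $[0,T']$
\begin{equation}\label{boot}
|y_k|\le C_0w,\qquad|y_j|\le\sqrt\kappa\,w\quad(J\le j<k).
\end{equation}
Here $C_0\ge4$ is an absolute constant fixed in Step 4, and $2C_0\delta\le1$. The first bound holds strictly on $[0,T]$, and the others hold strictly at $t=0$. By continuity, it is enough to assume \eqref{boot} up to some time and to prove strict inequalities up to that time.

\emph{Step 3: The slower oscillators.} Let $j<k$. The pair $(a_j-1,b_j+1)$ vanishes initially. It solves the first two linearised equations with a force bounded by
\[
C\nu_j(|y_j|^2+\kappa|y_j|+\kappa|y_{j+1}|+\varrho)\le CC_0\nu_j\kappa w.
\]
By \eqref{w},
\[
\int_0^t\nu_je^{\nu_j(t-t_1)}w(t_1)\,dt_1\le\frac{w(t)}{\sqrt K-1}.
\]
So Duhamel's formula and \eqref{lin} give $|a_j-1|+|b_j+1|\le C_K\kappa w$ for all $j<k$. The third equation now reads $i\nu_j^{-1}\dot c_j=(c_j-1)+O(C_K\kappa w)$, and the same argument bounds $c_j-1$. Thus
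\begin{equation}\label{slow}
|y_j|\le C_K\kappa w<\sqrt\kappa\,w,\qquad J\le j<k.
\end{equation}

\emph{Step 4: The $k$th oscillator.} For $\tau\ge0$, \eqref{rough} gives $|c_{k+1}|\le2+6\tau$. This is all that we use about the faster oscillators. It follows that
\[
\Big|\frac{dy_k}{d\tau}-\mathsf Ly_k\Big|\le C\big(C_0^2w^2+\sqrt\kappa\,w+\kappa(1+\tau)^2\big).
\]
Regarding $w$ as a function of $\tau$, we have for $0\le\tau\le\tau'$
\begin{gather*}
\int_0^\tau e^{-\tau_1}w^2\,d\tau_1\le2x_0^2e^\tau+C\theta^2e^{(2\mu-1)\tau}\le(2\delta+o(1))x_0,\\
\sqrt\kappa\int_0^\tau e^{-\tau_1}w\,d\tau_1\le\sqrt\kappa\,(x_0\tau'+C_K\theta)=o(1)x_0,\qquad
\kappa\int_0^\infty e^{-\tau_1}(1+\tau_1)^2d\tau_1\le\frac{Cx_0}M.
\end{gather*}
Duhamel's formula and \eqref{lin} yield, with an absolute constant $C_1\ge1$,
\[
|y_k-\sigma x_0e^\tau\e|\le C_1\theta e^{\mu\tau}+C_1\big(C_0^2\delta+M^{-1}+o(1)\big)x_0e^\tau.
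\]
Put $C_0=C_1+4$, and fix $\delta$ and $M$ so that $C_1(C_0^2\delta+M^{-1})\le1/20$. Then
\begin{equation}\label{grow}
|y_k-\sigma x_0e^\tau\e|\le C_1\theta e^{\mu\tau}+\tfrac1{10}x_0e^\tau.
\end{equation}
Since $|\e|=\sqrt5$, we get $|y_k|<C_0w$. This proves \eqref{boot}, and hence \eqref{slow} and \eqref{grow}, up to the time $T'$.

The last component of $\e$ is $1$, and $|c_k-1|^2\le C_0^2w^2\le w/10$. So \eqref{grow} gives
\begin{equation}\label{signal}
\sigma(|c_k|^2-1)\ge x_0e^\tau-C\theta e^{\mu\tau},\qquad0\le\tau\le\tau'.
\end{equation}
On $[0,T]$ we have $|c_k-1|\le\theta$. Therefore \eqref{sign} holds with $t_k=T'$.

\emph{Step 5: Passing on the sign.} Let $x=\sigma\xi(y_{k-1})$. The functional $\xi$ does not involve the third component. Applying it to the equations for $Y_{k-1}$, and using \eqref{slow}, we find
\[
\frac{dx}{d\tau}=\frac xK+\frac\kappa3\,\sigma(|c_k|^2-1)+O(C_K\kappa^2w),\qquad|x(T)|\le C_K\kappa\theta.
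\]
We integrate over $0\le\tau\le\tau'$ and insert \eqref{signal}. As $1/K<\mu$ and $\theta e^{\mu\tau'}=o(1)$,
\[
x(T')\ge\frac\kappa3\int_0^{\tau'}e^{(\tau'-\tau)/K}x_0e^\tau\,d\tau-o(1)\kappa=\kappa\Big(\frac{K\delta}{3(K-1)}-o(1)\Big).
\]
This exceeds $M\kappa$ if we take $K_0=1+\delta/(4M)$. Next, \eqref{w} and \eqref{slow} give
\[
|y_{k-1}(t)|\le C_K\kappa e^{-\mu\nu_k(T'-t)}\le\theta e^{-\nu_{k-1}(T'-t)},\qquad0\le t\le T'.
\]
Finally $|c_k(T')|\le2$. Thus $(P_{k-1})$ holds with $T'$ in place of $T$.
\end{proof}

\section{The domain and the corrector estimate}\label{s.dom}
The parameters are chosen in the order $N,\beta,\kappa,J$. Fix $N\ge8$ so large that $s=2^{1/N}$ satisfies $s\le K_0$ and $\lambda_*:=3/(s-1)>6$. For $\beta\in(0,1)$, to be fixed in Section \ref{s.red}, put
\[
r_j=s^{-j/2},\qquad\nu_j=r_j^{\beta-1},\qquad\eb_j=\nu_jr_j^2=r_j^{1+\beta},\qquad K=s^{(1-\beta)/2},\qquad\varpi=s^{3/2}.
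\]
From now on multiplicative constants may depend on $N,\beta,\kappa$, but not on $j$ or $J$. \emph{Exponents} denoted by $C$ or $c$ depend only on $N$.

\subsection{Boxes and windows}
Let $\alpha=(1,s^2,s^6)$ and $\alpha'=(s,s^3,s^4)$. Take boxes $B_j$, $j\ge J-1$, with sides $\pi r_j\alpha_l^{-1/2}$. Place them face to face, with centres on the $x_1$-axis, so that they accumulate at the origin. For $j\ge J$, let $B_j'$ have sides $\pi r_j(\alpha_l')^{-1/2}$, and put it on the upper $x_3$-face of $B_j$, with the centres of the touching faces coinciding. All these boxes are disjoint, and
\[
|B_j'|=|B_j|,\qquad|B_{j-1}|=\varpi|B_j|.
\]
Join $B_j$ to $B_{j-1}$, and $B_j$ to $B_j'$, by a \emph{window}: the open disc of radius $r_j/2$ at the centre of the common face. These two windows and the boxes $B_j,B'_j$ have \emph{level} $j$. Boxes sharing a window are \emph{adjacent}. The union $\Omega_0$ of all boxes and windows is a bounded domain.

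We work in \emph{level-$j$ units}, in which $x$, $t$ and $u$ are measured in multiples of $r_j$, $\nu_j^{-1}$ and $\nu_j^{1/2}$. Writing $\tau$ for the new time and $\eb=\eb_j$, equation \eqref{nls} becomes
\begin{equation}\label{nlsj}
i\partial_\tau u=-\eb^{-1}\Delta u+|u|^2u.
\end{equation}

\subsection{The model operator}
The model is $-\Delta+\m$ in $\Omega_0$, where the measure $\m$ is defined as follows in the units of each level.
\begin{itemize}
\item On a box, $\m=(V+\eb W)\,dx$ with $W=w_0+w_1\cos2X_1$. Here $V=\lambda_*-\sum\alpha_l>0$ on $B_j$, and $V=\lambda_*-\sum\alpha'_l>0$ on $B'_j$.
\item On a window, $\m=(\eb p)^{-1}dS$. Here $p$ is a positive multiple of a fixed smooth function on the plane of the window, which is positive on the window and zero elsewhere.
\end{itemize}
The constants $w_0,w_1$ and the multiples are chosen below. When level-$j$ units are used on nearby levels, we write $\m$ there in the same form, with $\eb=\eb_j$ and with $V,W,p$ rescaled accordingly.

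The \emph{frequency} $\lambda_\phi$ of a mode $\phi$ is its Dirichlet eigenvalue for $-\Delta+V$ in its box. For $\phi_n$ in $B_j$, in level-$j$ units, it is $\lambda_*+\sum\alpha_l(n_l^2-1)$, and likewise in $B_j'$. The frequency of $\phi_n$ in $B_{j+1}$ exceeds that of $\phi_m$ in $B_j$ by
\[
3+\sum_ls\alpha_l(n_l^2-1)-\sum_l\alpha_l(m_l^2-1).
\]
The powers of $s$ occurring in $\alpha$ differ from those occurring in $s\alpha$ and in $\alpha'$. Lemma \ref{le.pre}(a) therefore gives the following two facts.
\begin{enumerate}
\item[(R1)] Frequencies within a box are simple. Let $\phi^a_j$ and $\phi_j^b$ be the modes $\phi_{\mathbf1}$ of $B_j$ and $B_j'$, and let $\phi_j^c$ be the mode $-\phi_{\mathbf2}$ of $B_{j-1}$. The only pairs of modes in adjacent boxes with equal frequencies are $(\phi_j^a,\phi_j^b)$ and $(\phi_j^a,\phi_j^c)$, $j\ge J$.
\item[(R2)] Every other frequency of the same or an adjacent box differs from that of $\phi_n$ by at least $c|n|^{-C}$. A non-zero combination $\lambda_1-\lambda_2+\lambda_3-\lambda_4$ of frequencies of one box, with indices at most $\Lambda$, has modulus at least $c\Lambda^{-C}$.
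\end{enumerate}
We call $\phi_j^a,\phi_j^b,\phi_j^c$ the \emph{active} modes. We orient $X_1$ towards the smaller boxes, so that $\phi_j^c$ is positive near the window to $B_j$.

Write $\psi\sim\phi$ if $\psi=\phi$, or if the two modes form one of the pairs in (R1). For such modes put
\[
\mathsf b(\phi,\psi)=(W\phi,\psi)-\int p\,\partial_{\rm n}\phi\,\partial_{\rm n}\psi\,dS.
\]
The integral is over the windows common to their boxes, and each normal points out of the box of the mode concerned. The form $\mathsf b$ is real and symmetric. Choose the multiples in $p$ so that, in level-$j$ units,
\begin{equation}\label{off}
\mathsf b(\phi^a_j,\phi^b_j)=-\tfrac12\|\phi^a_j\|^2,\qquad
\mathsf b(\phi^a_j,\phi^c_j)=-\sqrt\kappa\,\|\phi^c_j\|^2=-\sqrt\kappa\,\varpi\|\phi_j^a\|^2.
\end{equation}
The averages of $W$ with the weights $\phi_{\mathbf1}^2$ and $\phi_{\mathbf2}^2$ are $w_0-w_1/2$ and $w_0$. So we can next choose $w_0,w_1$ in each box to make
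\begin{equation}\label{diag}
\frac{\mathsf b(\phi,\phi)}{\|\phi\|^2}=-\tfrac32-\tfrac{4K}3\kappa+\kappa\varpi,\quad-\tfrac32,\quad1-\tfrac4{3K}-\kappa
\qquad\text{for }\phi=\phi_j^a,\ \phi_j^b,\ \phi_j^c,
\end{equation}
again in level-$j$ units. For $\phi_J^c$ the term $\frac4{3K}$ is omitted. By self-similarity, these choices are independent of $j$ and $J$, except in the first box. In particular $\m\ge0$ when $J$ is large.

\subsection{Correctors}
\begin{theorem}\label{th.cor}
There is a domain $\Omega\subset\Omega_0$, with $\partial\Omega\setminus\{0\}$ of class $C^\infty$, having the following property. For each mode $\phi=\pm\phi_n$ of level $j$ with $|n|\le1/\eb_j$ there is a real function $\tilde\phi\in C_c^\infty(\Omega)$, supported within the levels $j-2,\dots,j+2$, such that in level-$j$ units
\begin{gather}
\|\tilde\phi-\phi\|_4\le C\eb|n|^C,\label{cor1}\\
\Big|(\nabla v,\nabla\tilde\phi)-\lambda_\phi(v,\tilde\phi)-\eb\sum_{\psi\sim\phi}\mathsf b(\phi,\psi)\frac{(v,\psi)}{\|\psi\|^2}\Big|\le C\eb^2|n|^C\|\nabla v\|,\qquad v\in H^1_0(\Omega).\label{cor2}
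\end{gather}
\end{theorem}

\begin{rem}
Let $A$ be the Dirichlet operator $-\Delta$ in $\Omega$, and let $g=\lambda_\phi\tilde\phi+\eb\sum\mathsf b(\phi,\psi)\|\psi\|^{-2}\psi$. Then \eqref{cor2} states that $\|\nabla(A^{-1}g-\tilde\phi)\|\le C\eb^2|n|^C$. This resolvent estimate takes the place of the corrector estimate in \cite[Section 5]{CS}. Nothing else about $\Omega$ is used below.
\end{rem}

We need the following form of the construction in \cite{CM,DMM}, which is proved in Appendix \ref{s.app}.

\begin{lem}\label{le.holes}
Let $\mathcal F$ be a family of Lipschitz functions vanishing outside $\Omega_0$. Suppose that each is supported in finitely many levels, that finitely many of them are non-zero on each box, and that $\varphi/p$ is bounded on each window for $\varphi\in\mathcal F$. Let numbers $\eta_\varphi>0$ be given. Then one can remove from $\Omega_0$ disjoint closed balls, finitely many at each level, and find a function $h$ with $0\le h\le1$, so that the remaining domain $\Omega_1$ has the following property. For each $\varphi\in\mathcal F$ we have $h\varphi\in H^1_0(\Omega_1)$, $\|h\varphi-\varphi\|_4\le\eta_\varphi$, and
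\[
\Big|(\nabla v,\nabla(h\varphi))-(\nabla v,\nabla\varphi)-\int v\varphi\,d\m\Big|\le\eta_\varphi\|\nabla v\|,\qquad v\in H^1_0(\Omega_1).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{th.cor}]
\emph{Step 1: Correction for the model.} Let $B$ be the box of $\phi$. In $B$, and in each adjacent box, solve
\[
(-\Delta+V-\lambda_\phi)\chi=-W\phi+\sum_{\psi\sim\phi}\frac{\mathsf b(\phi,\psi)}{\|\psi\|^2}\psi,
\]
with $\chi=-p\,\partial_{\rm n}\phi$ on the windows of $B$ and $\chi=0$ on the rest of the boundary. By (R1) and Green's formula, the definition of $\mathsf b$ is exactly the Fredholm condition for these problems. Put $\chi=0$ elsewhere.

The boundary data are smooth and supported in the interiors of the faces. By (R2), we can choose the solution with $\|\chi\|\le C|n|^C$. Subtract a smooth extension of the boundary data, reflect oddly, and apply elliptic regularity. This shows that $\chi$ belongs to $H^2$ of each box and is Lipschitz, and that it is $C^2$ up to each window from either side, with all these norms bounded by $C|n|^C$.

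On any window, let $[\partial_{\rm n}\chi]$ be the sum of the outer normal derivatives from the two sides. Let $\chi_2$ equal $-p[\partial_{\rm n}\chi]$ on each window, extended by a fixed cut-off in the normal direction. Set
\[
\varphi=\phi+\eb\chi+\eb^2\chi_2.
\]
For $v\in H^1_0(\Omega_0)$ consider $(\nabla v,\nabla\varphi)+\int v\varphi\,d\m$, and integrate by parts, box by box, in the terms containing $\phi+\eb\chi$. On a window the coefficient of $v$ is
\[
\partial_{\rm n}\phi+\eb[\partial_{\rm n}\chi]+\frac{\eb\chi+\eb^2\chi_2}{\eb p}=0.
\]
The volume terms give
\[
(\nabla v,\nabla\varphi)+\int v\varphi\,d\m=\lambda_\phi(v,\varphi)+\eb\sum_{\psi\sim\phi}\mathsf b(\phi,\psi)\frac{(v,\psi)}{\|\psi\|^2}+O(\eb^2|n|^C\|\nabla v\|).
\]
Here local $L^2$ norms of $v$ have been bounded by $C\|v\|_6\le C\|\nabla v\|$.

\emph{Step 2: Perforation.} Apply Lemma \ref{le.holes} to all these functions $\varphi$, with errors at most $\eb_j^2$ in level-$j$ units. Then $h\varphi$ satisfies \eqref{cor1} and \eqref{cor2} in $\Omega_1$. So does any $\tilde\phi\in C_c^\infty(\Omega_1)$ which is supported in the same levels and is close enough to $h\varphi$ in $H^1$.

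\emph{Step 3: Smoothing.} The supports of the functions $\tilde\phi$ form a locally finite family in $\R^3\setminus\{0\}$. Adding arcs, we include them in a connected set $\mathcal K\subset\Omega_1$ which is closed in $\R^3\setminus\{0\}$. Take $f\in C^\infty(\R^3\setminus\{0\})$, equal to $1$ on $\mathcal K$ and to $0$ outside $\Omega_1$, and a regular value $f_0\in(0,1)$. Let $\Omega$ be the component of $\{f>f_0\}$ containing $\mathcal K$. Since $H^1_0(\Omega)\subset H^1_0(\Omega_1)$, the estimates persist.
\end{proof}

\section{Reduction of energy solutions to the chain}\label{s.red}
In this paragraph we use the original units. Let $S=27/64$. For a sequence $Y^0=(a_j^0,b_j^0,c_j^0)_{j\ge J}$ with $|Y_j^0|\le3$, define the prepared data
\[
\mathcal U(Y^0)=\sum_{j\ge J}\sqrt{\nu_j/S}\,\big(a_j^0\tilde\phi_j^a+b_j^0\tilde\phi_j^b+\sqrt\kappa\,c_j^0\tilde\phi_j^c\big).
\]
Taking $v=\tilde\phi$ in \eqref{cor2} shows that $\|\nabla\tilde\phi\|\le C$ in level-$j$ units for the active modes. So the $j$th term has $H^1_0$ norm at most $C(\nu_jr_j)^{1/2}=Cr_j^{\beta/2}$, and
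\begin{equation}\label{small}
\|\nabla\mathcal U(Y^0)\|\le Cr_J^{\beta/2}.
\end{equation}
The \emph{amplitudes} $Y_j^u=(a_j^u,b_j^u,c_j^u)$ of a solution $u$ are defined by
\[
\big(a_j^u,\ b_j^u,\ \sqrt\kappa\,c_j^u\big)=e^{i\lambda_*t/r_j^2}\sqrt{S/\nu_j}\,\Big(\frac{(u,\phi_j^a)}{\|\phi_j^a\|^2},\ \frac{(u,\phi_j^b)}{\|\phi_j^b\|^2},\ \frac{(u,\phi_j^c)}{\|\phi_j^c\|^2}\Big).
\]

\begin{theorem}\label{th.red}
Let $\beta$ be sufficiently small, depending on $N$. Given $\kappa$, $\varrho$ and $T_*$, the following holds for all large $J$. For every $Y^0$ as above and every energy solution $u$ with data $\mathcal U(Y^0)$, there is a $(\varrho,T_*)$-solution of \eqref{ode} with $Y_j(0)=Y_j^0$ and
\[
|Y_j^u(t)-Y_j(t)|\le\varrho,\qquad0\le t\le T_*/\nu_j,\quad j\ge J.
\]
\end{theorem}

\begin{proof}
By \eqref{small} and the energy inequality, $\|\nabla u(t)\|\le1$ if $J$ is large. Fix a box $B$ of level $j$, and use level-$j$ units, with $0\le\tau\le4T_*$. Then
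\[
\|\nabla u\|\le\Theta:=\eb^{-\beta},\qquad\|u\|_6\le C\Theta.
\]
Let $\Lambda=\eb^{-\gamma}$, where $\gamma=\gamma(N)>0$ is so small that each of the finitely many expressions $\eb\Lambda^C$ below is at most $\eb^{1/2}$. We call a quantity \emph{negligible} if it is $O(\Theta^C\eb^c)$ with $c>0$. The implied constant may depend on $T_*$. The exponents depend only on $N$, so every negligible quantity that we meet tends to zero as $j\to\infty$, once $\beta$ is small.

\emph{Step 1: Testing with corrected modes.} For a mode $\phi$ of $B$ with index at most $\Lambda$, put
\[
z_\phi=e^{i\lambda_\phi\tau/\eb}\frac{(u,\phi)}{\|\phi\|^2},\qquad\tilde z_\phi=e^{i\lambda_\phi\tau/\eb}\frac{(u,\tilde\phi)}{\|\phi\|^2},
\]
and define $z_\psi$ in the same way in adjacent boxes. Test \eqref{nlsj} with $\tilde\phi$. By \eqref{cor1} and \eqref{cor2},
\begin{equation}\label{z}
\begin{gathered}
|\tilde z_\phi-z_\phi|\le C\eb\Lambda^C\Theta,\\
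i\partial_\tau\tilde z_\phi=\sum_{\psi\sim\phi}\frac{\mathsf b(\phi,\psi)}{\|\phi\|^2}z_\psi+e^{i\lambda_\phi\tau/\eb}\frac{(|u|^2u,\phi)}{\|\phi\|^2}+O(\eb\Lambda^C\Theta^3).
\end{gathered}
\end{equation}
In particular $|\partial_\tau\tilde z_\phi|\le C\Lambda^C\Theta^3$. Let $Z$ be a product of at most four of the $z_\phi$ or their conjugates, and let $|\omega|\ge c\Lambda^{-C}$. Replacing each $z_\phi$ by $\tilde z_\phi$ and integrating by parts, we obtain
\begin{equation}\label{osc}
\Big|\int_0^\tau e^{i\omega\tau_1/\eb}Z\,d\tau_1\Big|\le C\eb\Lambda^C\Theta^6.
\end{equation}

\emph{Step 2: The inactive modes stay small.} The indices of the active modes of $B$ form a product $\mathcal T_1\times\mathcal T_2\times\mathcal T_3$, where $\mathcal T_1\subset\{1,2\}$ and $\mathcal T_2=\mathcal T_3=\{1\}$. Fix $l\in\{1,2,3\}$. Let $\mathcal N$ be the set of $n$ with $|n|\le\Lambda$ and $n_l\notin\mathcal T_l$, let $P_{\mathcal N}$ be the corresponding projection, and put
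\[
\mathcal M=\sum_{n\in\mathcal N}|\tilde z_{\phi_n}|^2.
\]
By \eqref{cor1} and the form of the data, $\mathcal M(0)$ is negligible. By (R1), an inactive mode is related by $\sim$ only to itself, and $\mathsf b$ is real. Since $\|\phi_n\|^2=|B|/8$, \eqref{z} gives, up to negligible terms,
\[
\partial_\tau\mathcal M=\frac{16}{|B|}\Im(|u|^2u,P_{\mathcal N}u).
\]
By Lemma \ref{le.pre}(c), replacing $|u|^2u$ by $|P_\Lambda u|^2P_\Lambda u$ costs $O(\Theta^4\Lambda^{-1/16})$, which is negligible. Write $P_\Lambda u=\sum u_n\phi_n$. Symmetrising, we find
\[
\Im(|P_\Lambda u|^2P_\Lambda u,P_{\mathcal N}u)=\frac1{4i}\sum_{p,q,m,n}\big(1_{\mathcal N}(n)+1_{\mathcal N}(q)-1_{\mathcal N}(p)-1_{\mathcal N}(m)\big)\,u_p\bar u_qu_m\bar u_n\int\phi_p\phi_q\phi_m\phi_n\,dx.
\]
Suppose that $\lambda_{\phi_p}+\lambda_{\phi_m}=\lambda_{\phi_q}+\lambda_{\phi_n}$. Then $p_l^2+m_l^2=q_l^2+n_l^2$, by Lemma \ref{le.pre}(a). By Lemma \ref{le.pre}(b), either the integral vanishes, or $\{p_l,m_l\}=\{q_l,n_l\}$ and the bracket vanishes. The remaining terms number at most $\Lambda^{12}$, and by (R2) their time integrals satisfy \eqref{osc}. Hence $\mathcal M(\tau)$ is negligible.

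Let $u^{\rm act}$ be the projection of $u|_B$ onto the active modes. Every other index with $|n|\le\Lambda$ lies in one of the three sets $\mathcal N$. Together with Lemma \ref{le.pre}(c), this shows that $u-u^{\rm act}$ is negligible in $L^2(B)$. It is $O(\Theta)$ in $L^6(B)$, so it is negligible in $L^4(B)$ as well.

\emph{Step 3: The active modes.} For an active mode we may now replace $u$ by $u^{\rm act}$ in the cubic term of \eqref{z}, and discard the oscillating terms by \eqref{osc}. We have
\[
\frac{\int\phi_{\mathbf1}^4}{\int\phi_{\mathbf1}^2}=\frac{\int\phi_{\mathbf2}^4}{\int\phi_{\mathbf2}^2}=\Big(\frac34\Big)^3=S,\qquad
\frac{2\int\phi_{\mathbf1}^2\phi_{\mathbf2}^2}{\int\phi_{\mathbf1}^2}=\frac9{16}=\frac43S.
\]
Let $\phi'$ be the other active mode of $B$, with $z_{\phi'}=0$ if there is none. Up to a negligible error,
\[
z_\phi(\tau)=z_\phi(0)-i\int_0^\tau\Big(\sum_{\psi\sim\phi}\frac{\mathsf b(\phi,\psi)}{\|\phi\|^2}z_\psi+S\big(|z_\phi|^2+\tfrac43|z_{\phi'}|^2\big)z_\phi\Big)d\tau_1.
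\]
In $B_j$ the two active coefficients are $a_j^u/\sqrt S$ and $\sqrt{\kappa K}\,c_{j+1}^u/\sqrt S$. In $B_j'$ the active coefficient is $b_j^u/\sqrt S$. Insert \eqref{off} and \eqref{diag}, recalling that the equation for $c_{j+1}$ in \eqref{ode} is written in the time $\nu_{j+1}t=K\tau$. The result is exactly the integral form of \eqref{ode}.

More precisely, write \eqref{ode} as $\dot Y_j=\nu_jF_j(Y)$, and define
\[
Y_j(t)=Y_j^0+\nu_j\int_0^tF_j(Y^u(t_1))\,dt_1.
\]
We have shown that $Y_j-Y_j^u$ is negligible for $t\le2T_*/\nu_j$. The map $F_j$ is a cubic polynomial in $Y_{j-1},Y_j,Y_{j+1}$ and their conjugates, and these variables are $O(\Theta)$. Hence $\nu_j^{-1}\dot Y_j-F_j(Y)=F_j(Y^u)-F_j(Y)$ is negligible for $t\le T_*/\nu_j$. For $J$ large, both errors are at most $\varrho$ for all $j\ge J$.
\end{proof}

\section{Non-uniqueness in the energy space}\label{s.main}
\begin{theorem}\label{th.main}
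For every $\eta>0$ there are a bounded domain $\Omega\subset\R^3$, whose boundary is $C^\infty$ away from one point, and $u_0\in H^1_0(\Omega)$ with $\|\nabla u_0\|\le\eta$, such that the following hold.
\begin{enumerate}
\item Problem \eqref{nls} has two energy solutions $u^+$ and $u^-$ which do not coincide on any interval $[0,T]$, $T>0$.
\item There are $u_0^{n,\pm}\to u_0$ in $H^1_0(\Omega)$ such that \eqref{i2} holds for any energy solutions $u^{n,\pm}$ with these data.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $N$ as in Section \ref{s.dom} and $\beta$ as in Theorem \ref{th.red}, so that $1<K\le K_0$. Take $\kappa$, $T_*$ and $\varrho$ as in Theorem \ref{th.ode}, with $\kappa$ so small that $2M\kappa|\e|\le1$ and $\varrho\le\delta/40$. Finally, take $J$ so large that Theorem \ref{th.red} applies and the right-hand side of \eqref{small} is at most $\eta$.

Let $u_0$ be the prepared data of the constant sequence $Y_*$. Let $u_0^{n,\pm}$ be those of the sequence \eqref{data} with $\sigma=\pm1$. Then $\|\nabla(u_0^{n,\pm}-u_0)\|\le Cr_n^{\beta/2}\to0$. Let $u^{n,\pm}$ be any energy solutions with these data, and let $Y^\pm$ be the corresponding families from Theorem \ref{th.red}.

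Given $T>0$, fix $k>J$ with $T_*/\nu_k\le T$. For $n\ge k$, Theorem \ref{th.ode} provides times $t_k^\pm\le T$. At $t=\min(t_k^+,t_k^-)$, \eqref{sign} gives
\[
|c_k^+(t)|^2-|c_k^-(t)|^2\ge\frac\delta2-\frac\delta{10},\qquad|c_k^\pm(t)|\le2.
\]
So $|c_k^+(t)-c_k^-(t)|\ge\delta/10$, and the $c_k$-amplitudes of $u^{n,+}(t)$ and $u^{n,-}(t)$ differ by at least $\delta/20$. By the definition of the amplitudes,
\begin{equation}\label{gap}
\sup_{0\le t\le T}\|u^{n,+}(t)-u^{n,-}(t)\|\ge\frac\delta{20}\sqrt{\frac{\kappa\nu_k}S}\,\|\phi_k^c\|,\qquad n\ge k.
\end{equation}
The right-hand side is independent of $n$, which proves (2).

By Theorem \ref{th.ex}, along a common subsequence $u^{n,\pm}$ converge to energy solutions $u^\pm$ with data $u_0$, uniformly in $L^2(\Omega)$ on bounded time intervals. Inequality \eqref{gap} passes to the limit for every $T$. This proves (1).
\end{proof}

\begin{rem}
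The proof needs a boundary point at which the geometry is complicated at every scale. It does not decide uniqueness in smooth or Lipschitz domains. Nor do we claim that $u^\pm$ conserve energy. However, part (2) shows that no subclass of energy solutions, in particular not the conservative solutions in $C([0,T];H^1_0(\Omega))$, gives both existence and continuous dependence near $u_0$.
\end{rem}

\appendix
\section{Proof of Lemma \ref{le.holes}}\label{s.app}
Call each box and each window a \emph{piece}. We construct a function $h_P$ for each piece $P$, in such a way that the functions $1-h_P$ have disjoint compact supports in $\Omega_0$, and we put $1-h=\sum_P(1-h_P)$. For $\varphi\in\mathcal F$ and $v\in H^1_0(\Omega_1)$,
\begin{equation}\label{id}
(\nabla v,\nabla(h\varphi))-(\nabla v,\nabla\varphi)=(\nabla v,(h-1)\nabla\varphi)-(v,\nabla h\cdot\nabla\varphi)+(\nabla(\varphi v),\nabla h).
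\end{equation}
The right-hand side is a finite sum of contributions of the pieces, and each piece meets the supports of finitely many $\varphi$. It is therefore enough to treat one piece and finitely many $\varphi$, with an arbitrarily small error. We treat all the boxes first, and then the windows.

The measure $\varphi\,\m|_P$ has bounded density with respect to volume or area. By the Sobolev and trace inequalities, restricting $\m$ to a large compact subset of $P$ changes $\int_Pv\varphi\,d\m$ by an arbitrarily small multiple of $\|\nabla v\|$. The restricted measure $\m_P$ has bounded density.

Cover its support by a grid of cubes $q$ of side $2d$, with centres $x_q$. In the case of a window, take the centres in the plane of the window. For small $d$ these cubes lie in $\Omega_0$ and avoid those of the other pieces. Let $m_q=\m_P(q)$. In the ball $|x-x_q|<d$ put
\[
h_P(x)=\max\Big\{0,\ 1-\frac{m_q}{4\pi}\Big(\frac1{|x-x_q|}-\frac1d\Big)\Big\},
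\]
and put $h_P=1$ outside these balls. The holes are the closed balls on which $h_P=0$. Since $m_q=O(d^2)$, they are disjoint for small $d$. Clearly $h\varphi\in H^1_0(\Omega_1)$.

Direct computation gives $\|\nabla h_P\|^2=\sum m_q\le C$ and $\|1-h_P\|_1\le Cd^2$. Thus, as $d\to0$, $h_P-1\to0$ in $L^4$ and $\nabla h_P\rightharpoonup0$ in $L^2$. By Rellich's theorem, the first two terms on the right of \eqref{id} contribute $o(1)\|\nabla v\|$.

The function $\varphi v$ vanishes on the holes, and $h_P$ is harmonic in each annulus. Hence
\[
(\nabla(\varphi v),\nabla h_P)=\sum_qm_q\langle\varphi v\rangle_q,
\]
where $\langle\cdot\rangle_q$ is the mean over the sphere $|x-x_q|=d$. The Poincar\'e and trace inequalities in $q$ give
\[
\Big|m_q\langle\varphi v\rangle_q-\int_q\varphi v\,d\m_P\Big|\le Cd^{\,e-1/2}\|\nabla(\varphi v)\|_{L^2(q)},
\]
where $e=3$ for a box and $e=2$ for a window. There are $O(d^{-e})$ cubes, so the sum of these errors is $O(d^{1/2})\|\nabla v\|$. Taking $d$ small completes the proof. \qed

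\end{document}
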